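\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\newtheorem{theorem}{Theorem}

\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\PP{\mathbb P}\def\EE{\mathbb E}\def\eps{\varepsilon}
\def\cF{\mathcal F}\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cM{\mathcal M}
\def\SL{\mathrm{SL}(2,\R)}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}

\title{Rigidity of joinings and factors for rational billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider any rational polygon whose angles are neither all multiples of $\pi/4$ nor all multiples of $\pi/6$. We prove that in almost every direction its billiard flow has the finite extension joining property, and that each of its nontrivial measurable factors is a covering of translation surfaces.

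The same holds on every translation surface that satisfies an explicit Diophantine condition. If such a surface covers no other one, its flow in almost every direction is simple of all orders and prime.

These flows have no shear. The role of Ratner's slow divergence is played by a bound, in homology, on the deviation between the two orbits of a joining.
\end{abstract}

\section{Introduction}

A central question about zero entropy flows is how much of the rigidity of horocycle flows survives outside homogeneous dynamics. Ratner proved that all factors and joinings of horocycle flows are algebraic \cite{Ra1,Ra2}. Fayad and Kanigowski \cite{FK} brought a part of her theory to Arnol'd and Kochergin flows on the torus and deduced multiple mixing; see \cite{KKU} for higher genus. Multiple mixing for such flows has since been obtained by other means \cite{KR}, and a solution of Rokhlin's general problem has been announced \cite{OAI}. Describing joinings and factors is a finer problem, which these last two works do not address.

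We treat it for the most classical conservative surface flows, the billiards in rational polygons. Such a billiard unfolds to the straight line flow on a translation surface. This flow is uniquely ergodic in almost every direction \cite{KMS}, and is never mixing \cite{Ka}. Weak mixing was proved for almost every surface of genus at least two by Avila and Forni \cite{AF}. Unfoldings of polygons form a null set, and their case was settled much later by Arana-Herrera, Chaika and Forni \cite{ACF}, after the work \cite{AD} on Veech surfaces.

The next question goes back to Veech \cite{Ve1}, who asked whether a typical interval exchange is simple. Special simple examples are known \cite{dJ,FHZ}. On the other hand, Chaika and Eskin \cite{CE2} showed that almost every exchange of three intervals is not simple, and asked what happens for flows on translation surfaces. Here is an informal version of our result (see Theorems \ref{main} and \ref{prim} and Corollary \ref{bill}).

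\medskip
\noindent{\bf Theorem.} {\it Let $P$ be a rational polygon whose angles are neither all multiples of $\pi/4$ nor all multiples of $\pi/6$. In almost every direction, the billiard flow of $P$ is a finite extension of a simple and prime flow, and all its factors are geometric.}
\medskip

Let us fix the terminology. A {\em joining} of two probability preserving flows is an invariant measure of the product flow with the given marginals. A flow is {\em $2$-fold simple} if each of its ergodic self-joinings is the product measure or the graph of an invertible map commuting with the flow. It is {\em simple of all orders} if, moreover, pairwise independent ergodic self-joinings of any order are product measures. It is {\em prime} if its only factors are itself and a point. The following property is the one obtained in \cite{FK} for Arnol'd and Kochergin flows.

\begin{definition}{\em An ergodic flow $T$ has the {\em FEJ-property} if each ergodic joining of $T$ with an ergodic flow $S$ is either the product measure or a finite-to-one extension of $S$.}
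\end{definition}

In \cite{Ra2,FK,KKU} this property comes from shear: nearby orbits drift slowly along the flow direction. On a translation surface, nearby orbits keep a constant distance until a cone point separates them. So a different mechanism is needed.

Take two pairs of points on one orbit of a non-product ergodic self-joining, and connect the points of each pair by a path. Together with the two orbit segments, these paths form a loop. We show that the homology class of this loop, or more exactly its part that carries the periods, stays bounded on suitable renormalized surfaces. We call this the {\em BD-property}, for {\em bounded deviation}. The proof has three steps.
\begin{enumerate}
\item The offsets at which two orbit segments of length $2^n$ can be correlated form a set of size $2^{o(n)}$. This set depends only on the first $n$ digits of the slope in base $4$.
\item A class of moderate size is determined by its vertical period. So the class of our loop belongs to a short list, which again depends only on these digits.
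\item The next digits are independent of the list. Hence renormalization expands every large class of the list, faster than the class of the loop can grow.
\end{enumerate}
Only the direction is random in this argument, which is why it applies to an individual polygon.

\subsection{Diophantine surfaces}

A translation surface $X$ is a compact Riemann surface with a nonzero holomorphic $1$-form $\omega$. We denote by $\mu$ its normalized area. A {\em translation covering} is a holomorphic map $p:X\to X'$ with $p^*\omega'=\omega$. The surface $X$ is {\em primitive} if all such maps have degree one. Let $E\subset H^1(X,\R)$ be the plane spanned by the real and imaginary parts of $\omega$. Fix a Euclidean norm on $H^1(X,\R)$ and the associated distance between subspaces.

\begin{definition}\label{dioph}{\em The surface $X$ is {\em Diophantine} if
\begin{itemize}
\item[(D1)] $E$ contains no nonzero integer class;
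\item[(D2)] there is $A>0$ such that $\dist(E,\R a+\R b)\geq A^{-1}|a\wedge b|^{-A}$ for all independent $a,b\in H^1(X,\Z)$.
\end{itemize}}
\end{definition}

\begin{theorem}\label{main}
Let $X$ be Diophantine. In almost every direction, the translation flow on $X$ is weakly mixing and has the FEJ-property, and each of its nontrivial factors is given by a translation covering $X\to X'$.
\end{theorem}

\begin{theorem}\label{prim}
Let $X$ be Diophantine and primitive. In almost every direction, the translation flow on $X$ is simple of all orders and prime.
\end{theorem}

\begin{remark}{\em Weak mixing is known under (D1) alone \cite{ACF}; our proof gives it along the way. If (D1) fails, the flow has a circle factor in every direction and the FEJ-property fails. We do not know whether (D2), which says that $X$ is not extremely well approximated by torus covers, can be removed.}
\end{remark}

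\subsection{Rational billiards}

Let $P$ be a simply connected polygon with angles $\pi m_i/n_i$, in lowest terms, and let $N$ be the least common multiple of the $n_i$. The billiard flow in a typical direction is the translation flow on the unfolding $X_P$. The assumption on the angles made above means that $N\notin\{1,2,3,4,6\}$. The following is proved in Appendix \ref{app}.

\begin{proposition}\label{poly}
If $N\notin\{1,2,3,4,6\}$, then $X_P$ is Diophantine, whatever the lengths of the sides of $P$.
\end{proposition}

\begin{corollary}\label{bill}
If $N\notin\{1,2,3,4,6\}$, the conclusions of Theorem \ref{main} hold for the billiard in $P$. If $P$ is a triangle and $N\geq5$ is a prime number, the billiard flow is simple of all orders and prime in almost every direction.
\end{corollary}

\begin{proof}
We only have to check that $X_P$ is primitive in the second case. Its genus is $(N-1)/2\geq2$. Its group of periods is invariant under multiplication by $e^{2\pi i/N}$, so has rank at least $N-1$. A surface covered by $X_P$ therefore has the same genus, and the degree is one.
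\end{proof}

\subsection{Plan of the paper}

Section \ref{sec.bd} defines the BD-property and derives its consequences for joinings and factors. Section \ref{sec.dio} deduces the BD-property from three estimates. Two of them concern homology and are proved in Section \ref{sec.growth}. The third concerns spectral measures and is proved in Section \ref{sec.atoms}. Appendix \ref{app} contains the arithmetic lemmas.

\section{The BD-property}\label{sec.bd}

Put
$$a_t=\begin{pmatrix}2^t&0\\0&2^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.$$
For $A\in\SL$ we regard $AX$ as the measure space $(X,\mu)$ with a new flat structure. The vertical flows of $X$ and $a_tX$ differ by a linear change of time, so they have the same joinings.

On a surface $Y$, let $\hol(c)\in\R^2$ be the integral of $\omega$ along a path $c$. Let $\tau_\zeta$ be the straight line motion by $\zeta\in\R^2$, and let $\Delta_v$ be the graph joining of $\tau_{(0,v)}$. We consider the compact sets
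$$Z_Y(K,w)=\{(x,y):\text{some path from $x$ to $y$ has length at most $K$ and holonomy } w\}.$$

\begin{definition}\label{def.bd}{\em A sequence $Y_j=a_{t_j}X$ that converges in its stratum to a surface $Y$ is {\em regular} if
\begin{itemize}
\item[(R1)] no path between zeros of $Y$, equal or distinct, has a nonzero vertical holonomy;
\item[(R2)] for each $K$ there is $r>0$ such that, for large $j$, the holonomy of a loop of length at most $K$ on $Y_j$ is zero or has norm at least $r$;
\item[(R3)] $Y$ is primitive if $X$ is.
\end{itemize}
The vertical flow of $X$ has the {\em BD-property} if the following holds. For every family $\mathcal P$ of ergodic self-joinings whose weak closure does not contain $\mu\otimes\mu$, there are a regular sequence $(Y_j)$ and a constant $K$ such that
\begin{equation}\label{bd}
\sup_w\rho\big(Z_{Y_j}(K,w)\big)\longrightarrow1\qquad\text{for all }\rho\in\mathcal P.
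\end{equation}}
\end{definition}

\begin{theorem}\label{cons}
Suppose that the vertical flow of $X$ is weakly mixing and has the BD-property. Then its ergodic self-joinings other than $\mu\otimes\mu$ are finite-to-one. If $X$ is primitive, the flow is $2$-fold simple and its centralizer has no nontrivial compact subgroup.
\end{theorem}

\begin{theorem}\label{hasbd}
Let $X$ be Diophantine. For almost every $s\in[0,1)$, the vertical flow of $u_sX$ is weakly mixing and has the BD-property.
\end{theorem}

We first explain why these two statements imply the main results. We use three facts about weakly mixing $2$-fold simple flows.
\begin{itemize}
\item They are simple of all orders \cite{Ry,RT}.
\item Each nontrivial factor is the quotient by a compact subgroup $\Gamma$ of the centralizer \cite{Ve1,dJR}.
\item In a non-product ergodic joining with an ergodic flow $S$, a point of $S$ determines the image of the other coordinate in some such quotient up to finitely many choices. Indeed, the joining is relatively independent over a symmetric power of the quotient \cite[Theorem 4.1]{dJR}.
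\end{itemize}

\begin{proof}[Proof of Theorems \ref{main} and \ref{prim}]
The hypotheses are invariant under $\SL$, so it suffices to treat the directions in Theorem \ref{hasbd}. For primitive $X$, Theorem \ref{cons} and the facts above give Theorem \ref{prim} and the FEJ-property.

In general, take a translation covering $X\to X_0$ of maximal degree. It exists since, by (D1), $X$ covers no torus. The surface $X_0$ is primitive and Diophantine. Take a direction that is typical for $X$ and $X_0$, and in which all components of the fibre product $X\times_{X_0}X$ are ergodic \cite{KMS}.

Let $\rho$ be an ergodic joining of $X$ with $S$. If the induced joining of $X_0$ with $S$ is not the product, it is finite over $S$, and so is $\rho$. Otherwise, the relatively independent square of $\rho$ over $S$ gives a self-joining of $X$ lying above the product measure of $X_0\times X_0$. The latter is ergodic, so almost all ergodic components lie above it as well. They are not finite-to-one, hence they equal $\mu\otimes\mu$. Thus $\|\EE(f|S)\|_2=|\int f\,d\mu|$ for all $f$, and $\rho$ is the product.

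Now consider a nontrivial factor of $X$. By the FEJ-property its fibres are finite. So the relatively independent square of $X$ over it has finitely many ergodic components. Each projects to the graph of an element of the centralizer of $X_0$. Lying in the same fibre is a transitive relation, so these elements are closed under composition. They form a finite group, which must be trivial. The relation is therefore contained in $X\times_{X_0}X$, and by ergodicity it is a union of components. Such an equivalence relation defines an intermediate covering $X\to X'\to X_0$.
\end{proof}

The proof of Theorem \ref{cons} needs two lemmas. Loops of bounded length fall into finitely many homology classes. Hence, for given $Y,K,w$, there is $r>0$ with the following property:
\begin{equation}\label{local}
\begin{gathered}
\text{if $(x,y),(x',y')\in Z_Y(K,w)$, then a path from $x$ to $x'$ and a path}\\
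\text{from $y$ to $y'$, both shorter than $r$, have the same holonomy.}
\end{gathered}
\end{equation}
In particular, both projections of $Z_Y(K,w)$ have finite fibres.

\begin{lemma}\label{leaf}
Let $Y$ be primitive and satisfy {\rm(R1)}. A self-joining $\rho$ of its vertical flow that is carried by $Z_Y(K,w)$ equals $\Delta_v$ for some $v$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the group generated by the holonomies of paths between zeros. If $w\in\Pi+\{0\}\times\R$, we flow the second coordinate and enlarge $K$, so as to have $w\in\Pi$. In either case, a vertical vector cannot lie in $\Pi\pm w$ unless it lies in $\Pi$.

Let $F$ be the finite set consisting of the zeros and of all $x$ such that $(x,y)\in Z_Y(K,w)$ for some zero $y$. A path between points of $F$ has holonomy in $\Pi\cup(\Pi\pm w)$. We understand (R1) as applying to integer combinations of paths, that is, $\Pi$ contains no nonzero vertical vector; it is verified in this form in Section \ref{sec.dio}. So no vertical segment has both ends in $F$. Consequently, every vertical half-orbit avoiding $F$ is dense, and every $x\notin F$ has such a half-orbit.

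Let $A$ be the support of $\rho$ and $A_x$ its fibre over $x\notin F$. By compactness and \eqref{local}, for small $\zeta$ we have $A_{\tau_\zeta x}\subset\tau_\zeta A_x$. The number $\#A_x$ is constant along orbit segments avoiding $F$. Given $x'\notin F$, follow its dense half-orbit to a point near $x$. This gives $\#A_{x'}\leq\#A_x$, so $\#A_x$ is constant and the inclusions are equalities.

Thus $A$ is a finite unramified covering over $Y\setminus F$. Fill in the punctures of one of its components. We obtain a compact Riemann surface $C$ and two maps $p_1,p_2:C\to Y$ with $p_1^*\omega=p_2^*\omega$.

It remains to see that $p_1=p_2$, which is M\"oller's uniqueness of the primitive quotient \cite{Mo}. Here is the argument. Let $B$ be the quotient of the Jacobian of $Y$ by the largest abelian subvariety on which $\omega$ vanishes. Let $\alpha:Y\to B$ be the Abel--Jacobi map. The form $\omega$ comes from $B$, so by primitivity $Y$ is the normalization of $\alpha(Y)$. The map $\alpha p_1-\alpha p_2$ pulls this form back to zero. By the choice of $B$ it is a constant $b$. Translation by $b$ induces an automorphism of $Y$ preserving $\omega$. It has finite order, since the genus is at least two, and is then trivial by primitivity. Hence $p_1=p_2$.
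\end{proof}

Let $Y_j\to Y$ be regular. We identify $Y_j$ with $Y$ by piecewise affine homeomorphisms whose derivatives tend to the identity. Let $\rho_j$ be self-joinings with $\sup_w\rho_j(Z_{Y_j}(K,w))\to1$. Under these identifications, each weak limit of $\rho_j$ is a self-joining of the vertical flow of $Y$, carried by some $Z_Y(K,w)$.

\begin{lemma}\label{const}
If such $\rho_j$ converge to $\Delta_0$, there are $\zeta_j\to0$ with $\rho_j\{y=\tau_{\zeta_j}x\text{ on }Y_j\}\to1$.
\end{lemma}

\begin{proof}
There are $w_j$ and $r_j\to0$ such that, with probability tending to one, $(x,y)\in Z_{Y_j}(K,w_j)$ and $y=\tau_\zeta x$ for some $|\zeta|\leq r_j$. Then $w_j-\zeta$ is the holonomy of a loop of bounded length. So is the difference of two such vectors $\zeta$, and by (R2) it vanishes for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cons}]
Let $\rho\neq\mu\otimes\mu$ be ergodic, and apply \eqref{bd} to $\{\rho\}$. A set with finite fibres has positive measure, so $\rho$ is finite-to-one by ergodicity.

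Let $X$ be primitive. By Lemma \ref{leaf}, along a subsequence $\rho$ converges on $Y\times Y$ to some $\Delta_v$. Flow the second coordinate by $-v$ on $Y_j$ and apply Lemma \ref{const}. On sets of measure arbitrarily close to one, each coordinate determines the other. So $\rho$ is the graph of an invertible map.

Let $\Gamma$ be a compact subgroup of the centralizer, and apply \eqref{bd} to the graphs of its elements. Write $\rho_j(S)$ for the graph of $S$, transported from $Y_j$ to $Y$. Let $S,S'$ be independent and Haar distributed. Along a subsequence, the triple $(\rho_j(S),\rho_j(S'),\rho_j(S'S))$ converges in law. By Lemma \ref{leaf} the limit has the form $(\Delta_v,\Delta_{v'},\Delta_{v''})$.

Convergence to a graph is convergence in measure, which respects composition. So $v''=v+v'$. The variables $v,v'$ are independent, and all three have the same law. Its characteristic function equals its own square, hence $v=0$. Along a further subsequence, $\rho_j(S)\to\Delta_0$ for almost every $S$.

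Fix a small $r>0$ and then a large $j$. By Lemma \ref{const}, a set of $S$ of Haar measure greater than $1/2$ satisfies $S=\tau_\zeta$ on a set of area $0.99$, for some $|\zeta|<r$. Every element of $\Gamma$ is a product of two such elements. Outside a set of area $0.01$ near the zeros, the motions $\tau_\zeta$ with $|\zeta|<2r$ compose additively and are distinct. So every $S\in\Gamma$ equals $\tau_{\zeta(S)}$ on a set of area $0.97$, for a unique $|\zeta(S)|<2r$, and $\zeta$ is a homomorphism. Being bounded, it vanishes. Each $S$ thus fixes a set of positive measure, and is the identity by ergodicity.
\end{proof}

\section{BD-property for Diophantine surfaces}\label{sec.dio}

From now on $X$ is Diophantine and has area one, and $\omega=dx+i\,dy$. The letters $dx,dy$ always refer to $X$ itself, and also denote cohomology classes. The parameter $s$ is uniformly distributed in $[0,1)$. We write $T_t=T_t^s$ for the vertical flow of $u_sX$, which has velocity $(-s,1)$ on $X$.

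\subsection{Renormalization}

Put $s_n=4^{-n}\lfloor4^ns\rfloor$, let $\cF_n$ be the $\sigma$-algebra generated by $s_n$ (trivial for $n\leq0$), and let
$$X_n=a_nu_{s_n}X.$$
Then $a_nu_sX=u_rX_n$ with $0\leq r<1$. Also $X_{n+1}=a_1u_{i/4}X_n$, where the digit $i\in\{0,1,2,3\}$ is independent of $\cF_n$. We identify homology with cohomology by Poincar\'e duality. We will use the following results, after passing to a finite cover of the stratum where needed.

\begin{itemize}
\item[(F1)] \cite{EM,EMM,CE1} The closure $\cM$ of $\SL X$ carries an ergodic $\SL$-invariant probability $\nu$ of full support. If the orbit of $Y$ is dense in $\cM$, then $u_sY$ is generic for $(a_t,\nu)$ for almost every $s$.

\item[(F2)] \cite{Fo} The Hodge norm satisfies $|v|_{AY}\leq\|A\|\,|v|_Y$, and the $E$-component of a class $\gamma$ has norm $|\hol(\gamma)|$. The top Lyapunov exponent of $H^1$ is simple.

\item[(F3)] \cite{Wr,Fi1} Let $H_{\rm id}\supset E$ be the projection of the tangent space of $\cM$ to real absolute cohomology. It is a flat symplectic subbundle, defined over a totally real number field $\mathbf k$. Its Galois conjugates $H_\iota$ have a direct sum $H$, which is rational and has a rational flat complement. These splittings are orthogonal for the symplectic and Hodge forms.

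\item[(F4)] \cite{Fi2,EFW} On each $H_\iota$ the monodromy is Zariski dense in the symplectic group, and no Lyapunov exponent vanishes. The algebraic hull of the $\SL$-action is the stabilizer of $E$ in the Zariski closure of the monodromy.

\item[(F5)] \cite{BEW} Let $V$ be an $\SL$-equivariant bundle over $(\cM,\nu)$ whose cocycle is bounded on compact subsets of $\SL$. Suppose that $V$ has no proper nonzero measurable invariant subbundle. Then every lift of $\nu$ to the projectivization of $V$ that is invariant under all $a_t$ and $u_s$ is carried by the top Lyapunov subspace.
\end{itemize}

We write $|\cdot|_n$ and $\dist_n$ for the Hodge norm and distance at $X_n$. One step changes this norm, and flat lengths, by a factor at most $4$. Note that $|dy|_n=2^n$. Let $d=\dim H$, and let $\Lambda$ be the projection of the integer lattice to $H$. The holonomy of a loop depends only on its image in $\Lambda$.

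We call {\em blocks} the nonzero spaces among $E$, $H_{\rm id}\cap E^\perp$ and the $H_\iota$ with $\iota\neq{\rm id}$. The Zariski closure of the monodromy on $H$ is the full product of the groups $\mathrm{Sp}(H_\iota)$. Otherwise, by Goursat's lemma and Galois conjugation, $H_{\rm id}$ would be isomorphic to another $H_\iota$ on a finite cover, and the top exponent would not be simple. So the algebraic hull on $H$ is the product $G$ of the symplectic groups of the blocks.

The Lefschetz decompositions of the blocks split each $\bigwedge^jH$ into orthogonal continuous invariant subbundles, irreducible under $G$. We call them {\em pieces}, and denote by $\lambda_V$ the top exponent of a piece $V$, in base $2$. A piece is of one of two kinds. It may be spanned by a product of symplectic bivectors, and then its vectors have constant norm. Otherwise $\lambda_V\geq\lambda_*$, where $\lambda_*>0$ is the least top exponent of a block, and we call it {\em expanding}. Fact (F5) applies to all pieces.

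\subsection{Negligible families}

A {\em window} is a pair of integers $(n,l)$ with $n\geq0$, $l\geq1$. It stands for the time interval $[n,n+l]$.

\begin{definition}{\em A random family $\cJ$ of windows is {\em negligible} if, almost surely, the upper density of $\bigcup_{(n,l)\in\cJ,\,l\geq l_0}[n,n+l]$ tends to zero as $l_0\to\infty$.}
\end{definition}

Finite unions of negligible families are negligible.

\begin{lemma}\label{negl}
{\rm(a)} Let $F\geq0$ be a bounded function on $[0,\infty)$ with upper mean $\alpha$. The union of the intervals on which its average is at least $\eta$ has upper density at most $4\alpha/\eta$.

{\rm(b)} In the definition of a negligible family, $[n,n+l]$ may be replaced by $[n-Cl,n+Cl]$ for any $C\geq1$. In particular, a family is negligible if each of its long members lies in such a dilated member of a negligible family.

{\rm(c)} Let $0\leq\Xi_{n,l}\leq C$ be $\cF_{n+l}$-measurable, with $\EE(\Xi_{n,l}|\cF_{n-l})\leq Ce^{-cl}$. Then almost surely
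$$\lim_{l_0\to\infty}\limsup_{N\to\infty}\frac1N\sum_{n\leq N}\sum_{l\geq l_0}l\,\Xi_{n,l}=0.$$
\end{lemma}

\begin{proof}
(a) We may assume $\alpha<\eta/2$. For large $N$, such an interval meeting $[0,N]$ lies in $[0,2N]$. Extract a subcover of multiplicity two. Part (b) follows from (a), applied to the indicator function of the union.

(c) For fixed $l$, the variables $\Xi_{n,l}-\EE(\Xi_{n,l}|\cF_{n-l})$ have second moment $O(e^{-cl})$. They are orthogonal when the indices $n$ differ by at least $2l$. Their weighted double sum therefore has $L^2$ norm $O(\sqrt N)$. Apply Chebyshev's inequality and the Borel--Cantelli lemma along $N=2^i$, and use monotonicity in $N$.
\end{proof}

We will use (b) without further mention.

\subsection{Three estimates}

\begin{proposition}\label{growth}
There is a compact set $\cK\subset\cM$ such that the windows containing no $m$ with $X_m\in\cK$ are negligible. Moreover, let $V$ be a piece and $\eta>0$.

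{\rm(a)} The windows with $|v|_{n+l}>2^{(\lambda_V+\eta)l}|v|_n$ for some $v\in V$ are negligible.

{\rm(b)} There are $c,C>0$ and a negligible family $\cJ$, with $\{(n,l)\in\cJ\}\in\cF_{n+l}$, such that every $\cF_n$-measurable $v\in V$ satisfies
$$\PP\big((n,l)\notin\cJ\text{ and }|v|_{n+l}<2^{(\lambda_V-\eta)l}|v|_n\ \big|\ \cF_n\big)\leq Ce^{-cl}.$$

{\rm(c)} Suppose that each window is given an $\cF_n$-measurable list of at most $e^{cl/2}$ vectors of $V$. The windows in which a listed vector has $|v|_{n+l}<2^{(\lambda_V-\eta)l}|v|_n$ are negligible.
\end{proposition}

We call $m$ a {\em visit} if $X_m\in\cK$. Let $R$ bound the diameters of the surfaces in $\cK$.

\begin{proposition}\label{periods}
There is $\eps_1\in(0,1)$ with the following property. Let $F$ be either $E$ or $\{\gamma\in H:\int_\gamma dy=0\}$. The windows with $l\leq n$ for which some $\gamma\in\Lambda\setminus\{0\}$ satisfies
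$$|\gamma|_n\leq2^{\eps_1l}\quad\text{and}\quad\dist_n(\gamma,F)\leq2^{-l}$$
are negligible.
\end{proposition}

In the second case $\dist_n(\gamma,F)=2^{-n}|\int_\gamma dy|$.

A {\em test} is a triple $(f,g,\kappa)$, where $f,g$ are real Lipschitz functions bounded by $1$, $\int g\,d\mu=0$, and $0<\kappa<1$. Consider the condition
\begin{equation}\label{corr}
\Big|2^{-m}\int_0^{2^m}f(T^{s'}_tx)\,g(T^{s'}_ty)\,dt\Big|\geq\kappa.
\end{equation}
For a visit $m$, we define the set $S_m$ of {\em offsets}. It consists of the numbers $\int_cdy$, where $c$ has length at most $R$ on $X_m$ and its endpoints $x,y$ satisfy \eqref{corr} for some $s'\in[s_m,s_m+4^{-m})$. This set depends only on $s_m$.

\begin{proposition}\label{sparse}
Almost surely $T^s$ is weakly mixing. For every test and every $\delta>0$, the following windows $(m,l)$ are negligible: $l\leq m$, $m$ is a visit, and $S_m$ cannot be covered by $2^{\delta l}$ intervals of length $2^{m-l}$.
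\end{proposition}

We postpone the three proofs and first derive the BD-property.

\subsection{Proof of Theorem \ref{hasbd}}

Fix a countable set of tests such that every self-joining $\rho\neq\mu\otimes\mu$ satisfies $|\int f\otimes g\,d\rho|>\kappa$ for one of them. By compactness, finitely many tests suffice for a family $\mathcal P$ as in Definition \ref{def.bd}. So we fix finitely many tests; the null set of $s$ discarded below depends only on them. Put
$$\eps=\min(\eps_1,\lambda_*)/10,\qquad\eta=\eps/10.$$

\medskip\noindent{\bf Step 1. The lists.} For each test, each visit $m$ and each $l\leq m$, let
$$\mathcal L_{m,l}=\Big\{\gamma\in\Lambda:\ |\gamma|_m\leq2^{2\eps l},\ \int_\gamma dy\in S_m-S_m\Big\}.$$
This list is $\cF_m$-measurable. Suppose that $(m,l)$ is long and outside the families of Propositions \ref{periods} and \ref{sparse}. Then the vertical periods of distinct listed classes differ by more than $2^{m-l}$, so $\#\mathcal L_{m,l}\leq2^{2\delta l+1}$. Take $\delta$ small enough for Proposition \ref{growth}(c) to apply. Outside a negligible family, the component $\gamma^V$ in each block $V$ then satisfies
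\begin{equation}\label{listgrows}
|\gamma^V|_{m+l}\geq2^{(\lambda_V-\eta)l}|\gamma^V|_m\qquad\text{for all }\gamma\in\mathcal L_{m,l}.
\end{equation}

Let $\cJ$ consist of these exceptional windows, the windows without visits, and those of Proposition \ref{growth}(a) for the blocks. By Lemma \ref{negl}(b), there are a large $l_1$ and a set of integers $n$ of positive lower density, which we call {\em origins}, with the following property. If $l\geq l_1$, no window of length at least $\eta l/2$ that starts in $[n,n+3l]$ belongs to $\cJ$.

Let $n$ be an origin and $m=n+l$ a visit, with $l\geq l_1$. Then \eqref{listgrows} holds, and gaps between visits in $[n,n+3l]$ are at most $\eta l$. Moreover,
\begin{equation}\label{upper}
|v|_{m+l}\leq2^{(\lambda_V+\eta)l}|v|_i\qquad(v\in V,\ m\leq i\leq m+l).
\end{equation}
When $m+l-i<\eta l$, this last bound follows from the trivial one, $4^{\eta l}$.

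\medskip\noindent{\bf Step 2. The deviation classes.} Let $\rho$ be an ergodic self-joining with $|\int f\otimes g\,d\rho|>\kappa$ for one of our tests. Let $G_n$ be the set of pairs with complete orbits that satisfy \eqref{corr}, with $s'=s$, for all $m\geq n$. By the ergodic theorem, $\rho(G_n)\to1$.

For $z=(x,y)$, choose measurably a shortest path $c_m(z)$ from $x$ to $y$ on $X_m$. Let $z$ and $z'=(T_tx,T_ty)$ both lie in $G_n$. Form a loop by following $c_m(z)$, the orbit of $y$, the reverse of $c_m(z')$, and the reversed orbit of $x$. Let $D_m\in\Lambda$ be its class. Then
\begin{equation}\label{holD}
\hol(D_m)=\hol(c_m(z))-\hol(c_m(z')).
\end{equation}
At a visit, a loop has Hodge norm at most $C$ times its length. For visits $m'>m\geq n$ we therefore have
\begin{equation}\label{D}
\int_{D_m}dy\in S_m-S_m,\qquad|D_m^E|_m\leq C,\qquad|D_m-D_{m'}|_m\leq C4^{m'-m}.
\end{equation}
In the last bound the orbit segments cancel, so $C$ does not depend on $t$.

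We claim that, if $n$ is an origin,
\begin{equation}\label{claim}
|D_m|_m\leq2^{\eps(m-n)}\qquad\text{for all visits }m\geq n+l_1.
\end{equation}
If $2^m\geq|t|$, the whole loop has bounded length on $X_m$, and \eqref{claim} holds. We proceed by downward induction. Let $m=n+l$ be a visit, and assume \eqref{claim} for all later visits. Comparing with the next visit gives
$$|D_m|_m\leq4^{\eta l}\big(C+2^{\eps(1+\eta)l}\big)\leq2^{2\eps l}.$$
So $D_m\in\mathcal L_{m,l}$. Let $m=m_0<\dots<m_p$ be the visits in $[m,m+l]$, and write
$$D_m=D_{m_p}+\sum_{i<p}(D_{m_i}-D_{m_{i+1}}).$$
By the induction hypothesis, \eqref{upper} and \eqref{D}, for each block $V$,
$$|D_m^V|_{m+l}\leq4^{\eta l}2^{2\eps l}+Cl\,4^{\eta l}2^{(\lambda_V+\eta)l}\leq2^{(\lambda_V+4\eta)l}.$$
Now \eqref{listgrows} gives $|D_m^V|_m\leq2^{5\eta l}$. Summing over the blocks proves \eqref{claim}.

\medskip\noindent{\bf Step 3. Bounded deviation.} For each origin $n$, choose a visit $m\in[n+l_1,n+2l_1]$. These visits form a set $\mathcal N$ of positive lower density, independent of $\rho$. At them, $|D_m|_m\leq2^{2\eps l_1}$.

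By ergodicity, the values of $\hol\circ c_m$ along the returns of a typical orbit to $G_n$ are dense in the essential range of this function on $G_n$. By \eqref{holD}, this range is therefore finite, and its differences are holonomies of classes of bounded norm. On $\cK$ such classes are represented by loops of bounded length, which we may append to the paths $c_m(z)$. Hence, up to a null set,
$$G_n\subset Z_{a_mu_sX}(K,w_m)$$
for some $w_m$, with $K$ independent of $\rho$ and of $m\in\mathcal N$.

\medskip\noindent{\bf Step 4. A regular subsequence.} For $\nu$-almost every $Y$ the following hold.
\begin{itemize}
\item The group of relative periods of $Y$ contains no nonzero vertical vector. Indeed, only countably many rotations of a given surface violate this.
\item The holonomy of $Y$ is injective on $\Lambda$. Indeed, by Galois conjugation no nonzero $\gamma\in\Lambda$ is orthogonal to $H_{\rm id}$, so its period is a nonzero linear function on $\cM$.
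\item If $X$ is primitive, so is $Y$. Indeed, covers of a given degree form a closed invariant set, which does not contain $X$ and is therefore null.
\end{itemize}
These properties are invariant under $a_t$. Let $\Omega$ be the compact set of accumulation points of $(a_mu_sX)_{m\in\mathcal N}$. By (F1), the set $\bigcup_{0\leq t\leq1}a_t\Omega$ has positive measure. So some $Y\in\Omega$ has all three properties. They give (R1), (R2) and (R3), in this order, for a subsequence converging to $Y$. This proves \eqref{bd}. \hfill$\Box$

\section{Growth of classes and small periods}\label{sec.growth}

\subsection{Proof of Proposition \ref{growth}}

Arguments of this type appear in \cite{CE1}. Let $F$ be bounded and continuous on $\cM$, and $\eta>0$. We first show that the windows with
\begin{equation}\label{birk}
\Big|\frac1l\int_n^{n+l}F(a_tu_sX)\,dt-\int F\,d\nu\Big|>\eta
\end{equation}
are negligible. Put $F_L=|L^{-1}\int_0^LF\circ a_t\,dt-\int F\,d\nu|$, so that $\int F_L\,d\nu\to0$. On a long window satisfying \eqref{birk}, the average of $F_L$ is at least $\eta/2$. It remains to use (F1) and Lemma \ref{negl}(a).

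For an open set $U$, consider the open set
$$U^-=\{Y:\ u_{-r}a_{-t}Y\in U\text{ for all }r,t\in[0,1]\}.$$
If $a_{m+t}u_sX\in U^-$ for some $t\in[0,1]$, then $X_m\in U$. So, if $\nu(U^-)>p$, the windows in which $X_m\in U$ with frequency less than $p$ are negligible. A large relatively compact $U$ gives the set $\cK$.

For (a), let $F$ be $L^{-1}\log_2$ of the norm of $a_L$ on $V$, with $L$ so large that $\int F\,d\nu<\lambda_V+\eta/2$. Then use \eqref{birk} and subadditivity.

For (b), let $U_L$ be the open set of $Y$ such that all nonzero $v\in V$ satisfy
$$4^{-L}\sum_{0\leq i<4^L}\log_2\frac{|v|_{a_Lu_{i4^{-L}}Y}}{|v|_Y}>(\lambda_V-\eta/4)L.$$
We claim that $\nu(U_L^-)\to1$. Let $Y$ have a dense orbit. Take any $Y_L=u_{-r_L}a_{-t_L}Y$ with $r_L,t_L\in[0,1]$, and any nonzero $v_L$. Average the points $a_tu_r(Y_L,[v_L])$ over $t\in[0,L]$ and $r\in[0,1]$. The limits of these measures are invariant under $a_t$ and $u_s$, and they project to $\nu$ by (F1). By (F5), the logarithmic derivative of the norm along $a_t$ has mean $\lambda_V$ for each of them. Replacing the integral over $r$ by the sum above costs $O(1)$. Hence $Y\in U_L^-$ for large $L$, as claimed.

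Fix a large $L$. Let $\cJ$ be the family of windows in which $X_m\in U_L$ with frequency less than $p$, where $p$ is close to one. Put $\xi_m=\log_2(|v|_{m+L}/|v|_m)$. These variables are $O(L)$, and
$$\sum_{n\leq m<n+l}\xi_m=L\log_2\frac{|v|_{n+l}}{|v|_n}+O(L^2).$$
If $X_m\in U_L$, then $\EE(\xi_m|\cF_m)\geq(\lambda_V-\eta/4)L$. Azuma's inequality, applied to each residue class of $m$ modulo $L$, gives (b). Part (c) follows from (b), a union bound and Lemma \ref{negl}(c). \hfill$\Box$

\medskip
Call $(n,l)$ {\em $\delta$-thin} if some lattice $\bigwedge^j\Lambda$ has a nonzero vector with $|\cdot|_n<2^{-\delta l}$. This is an $\cF_n$-measurable condition. A long thin window has no visit in $[n,n+\delta l/(4d)]$. Hence the $\delta$-thin windows are negligible.

\subsection{Proof of Proposition \ref{periods}}

The proof is an induction on the dimension of rational subspaces, in the spirit of the non-divergence argument of Eskin and Margulis \cite{EMa}. A {\em wedge} is a nonzero vector $w=\gamma_1\wedge\dots\wedge\gamma_j$ with $\gamma_i\in\Lambda$ and $0<j<d$. Write $w=w^\circ+w'$, where $w'$ is its component in the expanding pieces. The norm of $w^\circ$ does not depend on time.

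Condition (D2) is used only through the next lemma, proved in Appendix \ref{app}.

\begin{lemma}\label{zero}
There is $A\geq1$ such that $|w'|_0\geq A^{-1}|w|_0^{-A}$ for every wedge $w$.
\end{lemma}

\begin{lemma}\label{later}
There is $\eps_0\in(0,1)$ such that the windows having a wedge with $|w|_n\leq2^{\eps_0l}$ and $|w'|_n\leq2^{-l}$ are negligible.
\end{lemma}

\begin{proof}
Let $w$ be such a wedge, with $l$ large. We have $|w^\circ|\leq2^{\eps_0l}$. If $\eps_0<1/(4A)$, Lemma \ref{zero} gives $|w'|_0\geq2^{-l/2}$. Let $n'<n$ be the last time at which $|w'|_{n'}\geq2^{-l/2}$, and put $l'=n-n'$. One step changes norms by a bounded factor, so $l'\geq cl$ and $|w|_{n'}\leq2^{\eps_0l}+1$.

Unless $(n',l')$ is $\eps_0$-thin, $w$ thus belongs to an $\cF_{n'}$-measurable list of at most $2^{C\eps_0l'}$ lattice vectors, with $C$ independent of $\eps_0$. The component of $w'$ that is largest at time $n'$ grows by a bounded factor at most in this window. For small $\eps_0$, Proposition \ref{growth}(c) shows that such windows $(n',l')$ are negligible. Their dilations contain $[n,n+l]$.
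\end{proof}

Say that $\gamma\in\Lambda$ is {\em $\eps$-special} for $(n,l)$ if $|\gamma|_n\leq2^{\eps l}$ and $\dist_n(\gamma,F)\leq2^{-l}$. Consider the statement
\begin{itemize}
\item[$(P_j)$] for some $\eps>0$, the windows with $l\leq n$ that have $j$ independent $\eps$-special vectors are negligible.
\end{itemize}
We need $(P_1)$. The covolume of $\Lambda$ is constant and $F\neq H$ by (D1), so $(P_d)$ follows from a determinant bound. Assume $(P_{j+1})$, with a constant $\eps'$, and take $\eps$ much smaller.

Let $(n,l)$ be long and have $j$ independent $\eps$-special vectors. Their wedge satisfies $|w|_n\leq2^{d\eps l}$. Put
$$l_1=\Big\lceil\frac{10d\eps l}{\lambda_*\eps_0}\Big\rceil,\qquad l_2=\Big\lceil\frac{2d\eps l}{\eps_0}\Big\rceil,\qquad n'=n-l_1.$$
Our vectors are $\eps'$-special for $(n',\lfloor l/2\rfloor)$. Outside the family given by $(P_{j+1})$, their span is the span of all $\eps'$-special vectors of this window. So the line $\R w$ is determined by $s_{n'}$ and $l$. Only boundedly many $l$ correspond to a given $l_1$, so Proposition \ref{growth}(c) applies to the components of $w'$ in the window $(n',l_1)$.

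If $|w'|_{n'}\leq2^{-l_2}$, then $|w|_{n'}\leq2^{d\eps l}+1\leq2^{\eps_0l_2}$, and $(n',l_2)$ belongs to the family of Lemma \ref{later}. Outside negligible families we therefore get
$$|w|_n\geq2^{\lambda_*l_1/2}\,2^{-l_2}>2^{d\eps l},$$
a contradiction. This proves $(P_j)$. \hfill$\Box$

\section{Absence of atoms at small scales}\label{sec.atoms}

Here we prove Proposition \ref{sparse}. Fix a test $(f,g,\kappa)$ and write $e(t)=e^{2\pi it}$. Let $\sigma=\sigma^s$ be the spectral measure of $g$, so that $\langle g\circ T_t,g\rangle=\int e(t\xi)\,d\sigma(\xi)$. Its mass is at most one. Put
$$A_n(\eps)=\sup\sigma\Big(\bigcup_k\,[\xi_k-\eps2^{-n},\xi_k+\eps2^{-n}]\Big),$$
where the supremum is over finite $2^{-n}$-separated sets $\{\xi_k\}$.

\begin{proposition}\label{atoms}
Almost surely, for every $\eta>0$ there is $\eps>0$ such that $\{n:A_n(\eps)>\eta\}$ has upper density at most $\eta$.
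\end{proposition}

In particular $\sigma$ has no atoms. Letting $g$ range over a countable set with dense span, we get weak mixing. We now show how the rest of Proposition \ref{sparse} follows.

\subsection{Proof of Proposition \ref{sparse}}

A measure that looks non-atomic at most scales has few large Fourier coefficients. This principle is familiar from inverse theorems for convolutions such as \cite{Ho}. The version we need has an elementary proof.

\begin{lemma}\label{fourier}
Let $\kappa',\eps\in(0,1/10)$. There is $C$ such that, for all $\psi$ with $\|\psi\|_{L^2(\sigma)}\leq1$ and all $l\leq m$, the set
$$W=\Big\{v:\ |v|\leq2^m,\ \Big|\int e(v\xi)\psi(\xi)\,d\sigma\Big|\geq\kappa'\Big\}$$
is covered by $C(l+3)^C3^b$ intervals of length $2^{m-l}$. Here $b$ is the number of $j\in[m-l,m+1]$ with $A_j(\eps)>\kappa'^2/100$.
\end{lemma}

\begin{proof}
Let $P_j$ be the conditional expectation, with respect to $\sigma$, on dyadic intervals of length $2^{-j}$. Put $\psi_v(\xi)=e(v\xi)\psi(\xi)$ and $\alpha=\eps\kappa'/10$. Choose $q$ with $4\pi2^{-q}\leq\alpha$. Let $L(v)$ be the set of $j\in[m-l,m+1]$ with $\|(P_{j+q}-P_j)\psi_v\|_2>\alpha$. By orthogonality, $\#L(v)\leq q/\alpha^2$.

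Let $v,v+h\in W$, with $2^j\leq|h|<2^{j+1}$ and $j\in[m-l,m+1]$. We claim that $j\in L(v)\cup L(v+h)$, or else $A_j(\eps)>\kappa'^2/100$. Suppose not. The function $e(h\xi)$ varies by at most $\alpha$ on intervals of length $2^{-j-q}$. Hence
$$\|P_j\psi_{v+h}-e(h\xi)P_j\psi_v\|_2\leq3\alpha.$$
Let $B$ be the set where this difference has modulus less than $\eps|P_j\psi_v|$. In each dyadic interval of length $2^{-j}$, membership in $B$ confines $e(h\xi)$ to a disc of radius $\eps$. So $B$ is covered there by three intervals of length $\eps2^{-j}$. Therefore $\sigma(B)\leq6A_j(\eps)$, and
$$\kappa'\leq\int|P_j\psi_v|\,d\sigma\leq\sigma(B)^{1/2}+3\alpha/\eps<\kappa'.$$
This proves the claim.

Split $W$ into at most $(l+3)^{q/\alpha^2}$ classes according to $L(v)$. Within one class, distances in $[2^j,2^{j+1})$ occur for at most $b+q/\alpha^2$ of our values of $j$. Go down through the scales. A set with all distances less than $2^{j+1}$ needs to be cut, into three parts, only at these values. This gives the required cover.
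\end{proof}

\begin{lemma}\label{reduce}
There are $\kappa'>0$ and $C$ such that, at every large visit $m$, the set $S_m$ is contained in $C$ translates of sets $W$ as in Lemma \ref{fourier}.
\end{lemma}

\begin{proof}
We use the flat coordinates of $X_m$. The orbits in \eqref{corr} then run for time one with velocity $(-r,1)$, $0\leq r<1$. Choose a small $\delta_1=\delta_1(\kappa,\cK)$, the inverse of an integer, with two properties. First, such an orbit spends time at most $\kappa/4$ within distance $20\delta_1$ of the zeros. Second, discs of radius $10\delta_1$ that avoid the zeros are embedded.

Cut $[0,1]$ into intervals of length $\delta_1$. On one of them both orbits start more than $10\delta_1$ away from the zeros, and the average of the integrand in \eqref{corr} has modulus at least $\kappa/2$. Replace $x,y$ by these starting points, extending the path $c$ along both orbits. This does not change $\int_cdy$.

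Fix a $(\kappa\delta_1/100)$-net, of bounded cardinality, in the set of points more than $10\delta_1$ away from the zeros. Let $p,q$ be net points next to $x,y$. Let $F(t),G(t)$ be the values of $f,g$ on the vertical lines through $p,q$. Let $h$ be the height of $y$ above $q$, minus the height of $x$ above $p$. On horizontal unit segments of $X_m$, the functions $f$ and $g$ vary by $O(2^{-m})$. Hence, for large $m$,
$$\Big|\int_0^{\delta_1}F(t)G(t+h)\,dt\Big|\geq\kappa\delta_1/4.$$
Also, $\int_cdy-2^mh$ is the integral of $dy$ along a path of bounded length from $p$ to $q$. So it takes boundedly many values.

Define $\varphi(q+(u,t))=F(t)$ for $|u|\leq\delta_1$ and $0\leq t\leq\delta_1$, and $\varphi=0$ elsewhere. This function depends only on $p,q$, and
$$|\langle g\circ T_{2^mh},\varphi\rangle|\geq\kappa\delta_1^2/2-O(2^{-m}).$$
Project $\varphi$ to the cyclic space of $g$. We find that $2^mh$ lies in a set $W$ with $\kappa'=\kappa\delta_1^2/4$.
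\end{proof}

Given $\eta<\kappa'^2/100$, take $\eps<1/10$ from Proposition \ref{atoms}. Let $(m,l)$ be a long window of the family in Proposition \ref{sparse}. By the two lemmas, $A_j(\eps)>\eta$ for a proportion at least $\delta/4$ of the $j\in[m-l,m+1]$. By Lemma \ref{negl}(a), the union of these windows has upper density $O(\eta/\delta)$. As $\eta$ is arbitrary, the family is negligible. \hfill$\Box$

\subsection{Proof of Proposition \ref{atoms}}

Put
$$\theta_m(\xi)=\dist_m(\xi\,dy,\Lambda).$$
Veech's criterion \cite{Ve2}, on which \cite{AF,AD,ACF} rely, says that $\theta_m(\xi)$ is small at most times when $\xi$ is an eigenvalue. We will prove a version of it for approximate atoms, and combine it with the following lemma.

\begin{lemma}\label{exc}
Almost surely, $\displaystyle\lim_{\beta\to0}\limsup_{N\to\infty}\frac1N\sum_{m\leq N}\sigma\{\theta_m<\beta\}=0$.
\end{lemma}

Both proofs use two elementary bounds, in which $\tau_{(u,0)}$ is the horizontal motion on $X$:
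\begin{equation}\label{split}
\begin{aligned}
\|g\circ T_t\circ\tau_{(u,0)}-g\circ T_t\|_2^2&\leq C(1+|t|)|u|,\\
\|g\circ T_t^s-g\circ T_t^{s'}\|_2^2&\leq C(1+|t|)^2|s-s'|.
\end{aligned}
\end{equation}
In each case the two trajectories from $x$ bound a parallelogram or a triangle. The set of $x$ for which this figure meets a zero has measure at most $C$ times its area. For the other $x$ we use the Lipschitz bound.

\medskip
Let $\eta>0$. By (F1) and Lemma \ref{exc}, there are a compact set $\cK'$ and $\beta>0$ such that
\begin{equation}\label{adm}
a_mu_sX\in\cK'\quad\text{and}\quad\sigma\{\theta_m<\beta\}\leq\eta/2
\end{equation}
for all $m$ outside a set of upper density $\eta/8$. We will choose a large integer $q$, and then put $l=20q^3$ and $\eps=2^{-l-2}$. Outside a set of $n$ of upper density $\eta$, at least half of the $m\in[n,n+l)$ satisfy \eqref{adm}. Fix such an $n$ and a finite $2^{-n}$-separated set $\{\xi_k\}$. Let $J_k=[\xi_k-\eps2^{-n},\xi_k+\eps2^{-n}]$. We must show that $\sigma(\bigcup J_k)\leq\eta$.

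Let $\chi$ be smooth, even and non-increasing on $[0,\infty)$, equal to $1$ on $[-1/4,1/4]$ and supported in $(-1/2,1/2)$. Write $\chi(\xi)=\int p(t)e(t\xi)\,dt$. For $m\geq n$ define $\Psi_m:X\to\ell^2$ by
$$\Psi_{m,k}(x)=\int p(t)\,g(T_{2^mt}x)\,e(-2^mt\xi_k)\,dt.$$
In the spectral representation, $\Psi_{m,k}$ is the function $\chi(2^m(\xi-\xi_k))$. These functions have disjoint supports and decrease with $m$. So the sum of $\|\Psi_{m-q}-\Psi_{m+q}\|_2^2$ over $m\geq n+q$ is at most $2q$. We can therefore choose $m\in[n+q,n+l-q]$ that satisfies \eqref{adm} and
\begin{equation}\label{quiet}
\|\Psi_{m-q}-\Psi_{m+q}\|_2\leq1/q.
\end{equation}

The large sieve inequality states that, for a unit interval $I$ and $1$-separated real numbers $\alpha_k$,
$$\sum_k\Big|\int_IF(t)e(-\alpha_kt)\,dt\Big|^2\leq C\int_I|F|^2.$$
Apply it on each unit interval and use the rapid decay of $p$. This shows that $\Psi=\Psi_{m+q}$ is bounded pointwise by an absolute constant.

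From now on $\tau$ denotes motion on $a_mu_sX$. The same argument and \eqref{split} give
$$\|\Psi_{m-q}\circ\tau_{(u,0)}-\Psi_{m-q}\|_2^2\leq C|u|2^{-q}.$$
The spectral representation gives
$$\sum_k\|\Psi_k\circ\tau_{(0,v)}-e(2^mv\xi_k)\Psi_k\|_2^2\leq Cv^24^{-q}.$$
Together with \eqref{quiet}, for every horizontal or vertical vector $\zeta=(u,v)$ of length at most $Q$ we get
\begin{equation}\label{equiv}
\sum_k\|\Psi_k\circ\tau_\zeta-e(2^mv\xi_k)\Psi_k\|_2^2\leq C(Q)q^{-2}.
\end{equation}

On each surface in $\cK'$, choose an integer homology basis $(\gamma_i)$ of bounded norm. Through each regular point, every $\gamma_i$ is represented by a loop of horizontal and vertical segments avoiding the zeros. Such a loop can be translated to nearby base points, and it persists on nearby surfaces. By compactness, for each $\alpha>0$ there is $Q$ with the following property. All but area $\alpha$ of the surface is covered by $Q$ open sets. For each of these sets and each $i$, a composition of at most $Q$ motions as in \eqref{equiv} returns every point of the set to itself along the class $\gamma_i$.

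These motions preserve area, and $\Psi$ is bounded. Hence
$$\sum_k\Big|e\Big(\xi_k\int_{\gamma_i}dy\Big)-1\Big|^2\|\Psi_k\|_2^2\leq C\alpha+C(Q)q^{-2}.$$
Summing over $i$, we obtain
$$\sum_k\theta_m(\xi_k)^2\|\Psi_k\|_2^2\leq C(\cK')\big(\alpha+C(Q)q^{-2}\big).$$
Now $\sigma(J_k)\leq\|\Psi_k\|_2^2$, and $|\theta_m-\theta_m(\xi_k)|\leq2^{-q}$ on $J_k$. If $2^{-q}<\beta/2$, it follows that
$$\sigma\Big(\bigcup_kJ_k\Big)\leq\sigma\{\theta_m<\beta\}+4\beta^{-2}C(\cK')\big(\alpha+C(Q)q^{-2}\big).$$
Choosing first $\alpha$ and then $q$ makes this at most $\eta$. \hfill$\Box$

\subsection{Proof of Lemma \ref{exc}}

There are too many frequencies for a union bound. We use instead that, at resolution $2^{-n}$, the measure $\sigma$ is almost dominated by weights that do not depend on the later digits of $s$. Let $I_{n,k}=[k2^{-n},(k+1)2^{-n})$.

\begin{lemma}\label{transfer}
Let $0<c<1$ and $N\geq n+l$. Let $B_k\in\cF_N$, $k\in\Z$, be events with $\PP(B_k|\cF_n)\leq Ce^{-cl}$. Then
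$$\sum_k\mathbf 1_{B_k}\,\sigma(I_{n,k})\leq\Xi,$$
where $\Xi$ is $\cF_N$-measurable, $0\leq\Xi\leq C'$ and $\EE(\Xi|\cF_n)\leq C'e^{-cl/4}$.
\end{lemma}

\begin{proof}
Put $\Phi_k^s=2^{-n}\int_0^{2^{n-1}}e(-k2^{-n}t)\,g\circ T^s_t\,dt$. By the spectral theorem, $\sigma(I_{n,k})\leq C\|\Phi_k^s\|_2^2$. Let $j=\lfloor cl/4\rfloor$ and $s'=s_{n+j}$. Parseval's identity and \eqref{split} give
$$\sum_k\|\Phi_k^{s'}\|_2^2\leq1,\qquad\sum_k\|\Phi_k^s-\Phi_k^{s'}\|_2^2\leq C4^{-j}.$$
So we may take $\Xi=C\sum_k\mathbf 1_{B_k}\|\Phi_k^{s'}\|_2^2+C4^{-j}$. The weights are $\cF_{n+j}$-measurable, and $\PP(B_k|\cF_{n+j})\leq4^j\PP(B_k|\cF_n)$. This gives the bound on the expectation.
\end{proof}

For $l\leq n$, let $Q_{n,l}$ be the set of $\xi$ for which some $\gamma\in\Lambda$ satisfies
\begin{equation}\label{excursion}
|\xi\,dy-\gamma|_n\geq1/4\qquad\text{and}\qquad|\xi\,dy-\gamma|_j\leq1\quad\text{for }n\leq j\leq n+l.
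\end{equation}

\begin{lemma}\label{long}
Outside a negligible family of windows, $\sigma(Q_{n,l})\leq\Xi_{n,l}$, with $\Xi_{n,l}$ as in Lemma \ref{negl}{\rm(c)}.
\end{lemma}

\begin{proof}
Let $l$ be large and let $\xi,\gamma$ satisfy \eqref{excursion}. Write $\gamma^\perp$ for the component of $\gamma$ orthogonal to $E$, and fix a small $\delta\in(0,\lambda_*/4)$.

\medskip\noindent{\bf Case 1.} $|\gamma^\perp|_n\geq2^{-\delta l}$. Let $\xi\in I_{n,k}$. Then $|k2^{-n}dy-\gamma|_n\leq2$. Unless $(n,l)$ is $\delta$-thin, this leaves at most $C2^{d\delta l}$ choices for $\gamma$, determined by $k$ and $s_n$.

Since $|\gamma^\perp|_{n+l}\leq1$, one block component of $\gamma$ grows by less than $2^{\lambda_*l/2}$. Apply Proposition \ref{growth}(b) with $\eta=\lambda_*/2$. Outside its negligible family, $s$ lies in an event $B_k\in\cF_{n+l}$ with $\PP(B_k|\cF_n)\leq C2^{d\delta l}e^{-cl}$. For small $\delta$, Lemma \ref{transfer} applies.

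\medskip\noindent{\bf Case 2.} $|\gamma^\perp|_n<2^{-\delta l}$. Write $\gamma^E=-a\,dx+b\,dy$. The $E$-component of $\xi\,dy-\gamma$ is
$$a(dx+s\,dy)+(\xi-b-as)\,dy.$$
At time $j$ its norm is comparable to $2^{-j}|a|+2^j|\xi-b-as|$. So \eqref{excursion} gives
\begin{equation}\label{slope}
|\xi-b-as|\leq C2^{-n-l},\qquad|a|\geq c2^n.
\end{equation}

Put $l'=\lfloor\eps_1\delta l/10\rfloor$ and $n'=n-l'$, and let $\xi\in I_{n',k}$. Then
$$|k2^{-n'}dy-\gamma|_{n'}\leq4^{l'}+1,\qquad|\gamma^\perp|_{n'}\leq4^{l'}2^{-\delta l}.$$
Apply Proposition \ref{periods}, with $F=E$ and the window $(n',\lfloor\delta l/2\rfloor)$, to the difference of two solutions. Outside a negligible family, at most one $\gamma$ satisfies these inequalities. So $a$ and $b$ are determined by $k$ and $s_{n'}$.

By \eqref{slope}, $s$ then lies in an interval of length $C2^{-l'}4^{-n'}$, determined by $k$ and $s_{n'}$. Enlarge it by $4^{-n}$ on each side to obtain an event $B_k\in\cF_n$ with $\PP(B_k|\cF_{n'})\leq C2^{-l'}$. Lemma \ref{transfer} applies at the scale $n'\geq n-l$.
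\end{proof}

We can now prove Lemma \ref{exc}. Fix $n_1$, and suppose that $m>n_1$ and $|\xi\,dy-\gamma|_m<\beta$. Let $n\geq0$ be the least integer such that $|\xi\,dy-\gamma|_j\leq1$ for all $j\in[n,m]$. There are three possibilities.
\begin{enumerate}
\item $n\leq n_1$. For a given $\xi$, only finitely many $\gamma$ are possible. Almost surely $|\gamma^\perp|_m\to\infty$ for every $\gamma\neq0$, by (D1) and Proposition \ref{growth}(c) for the windows $(0,m)$. For $\gamma=0$ we have $|\xi\,dy|_m=2^m|\xi|$, and $\sigma\{0\}=0$ by ergodicity \cite{KMS}. So the measure of these $\xi$ tends to zero as $m\to\infty$.

\item $n>n_1$ and $m-n>n$. Then $\xi\in Q_{n,n}$. A negligible family contains only finitely many windows $(n,n)$, and $\sum_n\EE\,\Xi_{n,n}<\infty$. So almost surely $\sum_{n>n_1}\sigma(Q_{n,n})\to0$ as $n_1\to\infty$.

\item $n>n_1$ and $l=m-n\leq n$. Then $\xi\in Q_{m-l,l}$ and $l\geq l_0=\log_4(1/(4\beta))$. The measure of these $\xi$ is at most $\sum_{l\geq l_0}\Xi_{m-l,l}$, unless $m$ lies in an exceptional window of length at least $l_0$. By Lemma \ref{negl}(c), its upper mean in $m$ tends to zero with $\beta$.
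\end{enumerate}
Letting $\beta\to0$ and $n_1\to\infty$ proves Lemma \ref{exc}. \hfill$\Box$

\appendix
\section{Proofs of Proposition \ref{poly} and Lemma \ref{zero}}\label{app}

We use Liouville's inequality. Consider a nonzero element of a fixed number field, with bounded denominator and all conjugates at most $B\geq1$ in modulus. Then it has modulus at least $cB^{-A}$.

\begin{proof}[Proof of Proposition \ref{poly}]
The unfolding has an automorphism that multiplies all periods by $\zeta=e^{2\pi i/N}$. The number $\alpha=2\cos(2\pi/N)$ is algebraic and irrational. For an integer cycle $\gamma_0$, let $\gamma_1,\gamma_2$ be its first two images.

Since $1+\zeta^2=\alpha\zeta$, every $a\in E$ satisfies $a(\gamma_0)+a(\gamma_2)=\alpha\,a(\gamma_1)$. If $a$ is an integer class, this forces $a(\gamma_1)=0$. As $\gamma_1$ is arbitrary, we get (D1).

Now take $\gamma_0$ with nonzero period. Then $(dx\wedge dy)(\gamma_0,\gamma_1)\neq0$, and the linear function
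$$L(w)=w(\gamma_0,\gamma_2)-\alpha\,w(\gamma_0,\gamma_1)$$
vanishes at $dx\wedge dy$. Let $w=a\wedge b$ be integral, with $\R a+\R b$ close to $E$. Then $w(\gamma_0,\gamma_1)\neq0$, so $L(w)\neq0$ and $|L(w)|\geq c|w|^{-A}$. The distance between the two planes is at least $c|L(w)|/|w|$, which gives (D2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{zero}]
Let $W$ be the subspace represented by $w$. For an arbitrary real subspace, $w'=0$ means that $w$ is fixed by $G$, that is, $W$ is a sum of blocks. Apply the \L ojasiewicz inequality to $|w'|/|w|$ on the Grassmannian. It then suffices to show that $\dist(W,U)\geq c|w|^{-A}$ for each sum of blocks $U$ of the same dimension as $W$.

If $\mathbf k=\Q$, then $U$ is $E$ or $H\cap E^\perp$. Apply (D2) to $W$, or to its symplectic complement in $H$, which is a rational plane of comparable height.

Let $\mathbf k\neq\Q$, and let $\pi_\iota$ be the projection onto $H_\iota$. By Galois conjugation, the rank $r$ of $\pi_\iota$ on $W$ does not depend on $\iota$. On $U$, the rank of $\pi_\iota$ is zero or full for $\iota\neq{\rm id}$. Since $U\neq0,H$, the ranks on $U$ are not all equal. If $W$ is close to $U$, then $r$ is at least the largest of them. So $\bigwedge^r\pi_\iota$ vanishes on $\bigwedge^rU$ for some $\iota$.

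By Minkowski's theorem, $W$ is spanned by lattice vectors of norm $O(|w|)$. The wedge of some $r$ of them has a nonzero image under $\bigwedge^r\pi_\iota$. By Liouville's inequality this image has norm at least $c|w|^{-A}$. It is also $O(|w|^r\dist(W,U))$, and the bound follows.
\end{proof}

\end{document}
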